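\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[utf8]{inputenc}
\numberwithin{equation}{section}

\newtheorem{teo}{Theorem}[subsection]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lemma}[teo]{Lemma}
\newtheorem*{teon}{Theorem}
\theoremstyle{definition}
\newtheorem{defin}[teo]{Definition}
\newtheorem{rmk}[teo]{Remark}

\newcommand{\mc}{\mathcal}
\newcommand{\Oo}{\mathcal O}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\p}{\mathbb P}
\newcommand{\A}{\mathbb A}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ord}{ord}

\title[Pointed curves of genus three over the integers]{Moduli of pointed curves of genus three:\\ a smooth projective model over the integers}
\author{Claude}
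\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every $n\geq 9$ the moduli space $\mc M_{3,n}$ is a dense open subscheme of a smooth projective scheme over $\Z$. The construction starts from a quotient of the space of log canonically embedded curves. Its semistable points are of two types, Gorenstein curves and plane quartics with rational tails, and we determine the singularities and the stabilizers for both types in every characteristic. As an application, Galois representations attached to Siegel cusp forms of degree three and level one occur in varieties with good reduction at every prime.
\end{abstract}
\maketitle

\section{Introduction}
The goal of this paper is to realize modular forms of genus three in the cohomology of smooth projective schemes over $\Z$.

The question of which varieties over $\Q$ have good reduction everywhere goes back to Shafarevich and Mazur \cite{maz}, and the main results about it are restrictions. Fontaine \cite{fon} and Abrashkin \cite{abr} proved that such a variety has $h^{i,j}=0$ for $i\neq j$ and $i+j\leq 3$. Schr\"oer \cite{sch} excluded Enriques surfaces. Other surfaces are treated by Bernasconi, Martin and Patakfalvi \cite{bmp}, and hypersurfaces by Chenevier \cite{che}. The examples that we know from the literature, such as flag varieties, toric varieties and $\overline{\mc M}_{0,n}$, have cohomology of Tate type.

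Stacks behave differently. The stack $\overline{\mc M}_{3,n}$ is smooth and proper over $\Z$. Its cohomology involves Siegel modular forms of degree three \cite{bfg}, and also Teichm\"uller modular forms which do not come from $\mc A_3$ \cite{cfg}. The obstacle to passing to a scheme is that some stable curves in characteristic $p$ have automorphisms of order $p$, so that the coarse space has wild quotient singularities. Level structures remove the automorphisms, but they introduce bad primes. Our main result, Theorem \ref{main}, overcomes this obstacle.

\begin{teon}
For every $n\geq 9$ there is a smooth projective scheme $X_n$ over $\Z$, with geometrically connected fibers, which contains $\mc M_{3,n}$ as a dense open subscheme.
\end{teon}

The proof replaces the curves with wild automorphisms by more singular, and sometimes non-reduced, curves whose automorphism group schemes are diagonalizable. The remaining stack structure is removed by a theorem of Bergh \cite{ber}. The closest earlier constructions are the Gorenstein compactifications of Smyth \cite{smy} in genus one, studied over $\Z$ by Lekili and Polishchuk \cite{lp}, and those of Battistella \cite{bat} in genus two. Ours comes from geometric invariant theory, in the manner of Mumford \cite{mum} and Gieseker \cite{gie}, applied to the embedding by $\omega(p_1+\dots+p_n)$ that Kapranov used in genus zero \cite{kap}. The main difficulty in genus three is that a semistable curve can contain a plane quartic. Such a curve is not log canonically embedded, it need not be Gorenstein, and the parameter space can be singular at it.

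We deduce the following in Theorem \ref{galois}. Here $\mathbb V_\lambda$ is the $\overline\Q_\ell$-local system of weight $|\lambda|$ attached to a partition $\lambda$ with at most three parts, and $H_!$ is the image of compactly supported cohomology in ordinary cohomology.

\begin{teon}
Let $\rho$ be an irreducible constituent of the Galois representation $H^i_!(\mc A_3,\mathbb V_\lambda)$ or $H^i_!(\mc M_3,\mathbb V_\lambda)$, and put $w=i+|\lambda|$. If $0$ or $w$ is a Hodge--Tate weight of $\rho$, then $\rho$ occurs in the cohomology of degree $w$ of a smooth projective scheme over $\Z$.
\end{teon}

Every Siegel cusp eigenform of degree three, level one and weight $k_1\geq k_2\geq k_3\geq 4$ gives such a constituent, see Remark \ref{siegel}.

In \S\ref{s2} we set up the stability condition, and in \S\ref{s3} we describe the semistable curves. In \S\ref{s4} and \S\ref{s5} we analyze the singularities and the stabilizers of the semistable locus. The two theorems are proved in \S\ref{s6}.

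\section{Log canonical curves and their stability}\label{s2}

\subsection{Curves and subcurves}\label{conv}
A \emph{curve} is a projective scheme $C$ of pure dimension one, without embedded points, over an algebraically closed field $\Bbbk$. A \emph{subcurve} $Y\subset C$ is a closed subscheme which is a curve or is empty. A \emph{component} $F$ is always taken with its reduced structure, and $\mu_F$ is its multiplicity in $C$.

By duality, $Y\mapsto\omega_Y=\mc Hom(\Oo_Y,\omega_C)$ is a bijection between subcurves and saturated subsheaves of $\omega_C$, and the annihilator of $\omega_Y$ is $I_Y$. A map from a line bundle $A$ to $\omega_C$ factors through an injection $A|_Y\to\omega_Y$ with cokernel of finite length. We call $Y$ its \emph{support}.

If $C$ is Gorenstein, the residual subcurve $Y'$ is defined by $\omega_Y=I_{Y'}\omega_C$. The number
$$\kappa_C(Y):=\deg\omega_C|_Y+2\chi(\Oo_Y)=\chi(\Oo_Y)+\chi(\Oo_{Y'})-\chi(\Oo_C)$$
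is the length of $Y\cap Y'$ when $Y$ and $Y'$ have no common component. A point at which $Y\cap Y'$ has length one is a node. Indeed, the maximal ideal $\mathfrak m$ of $\Oo_Y$ at that point is isomorphic to $\omega_Y$. Hence $\mathrm{End}(\mathfrak m)=\Oo_Y$, which forces $Y$ to be smooth there, and the same holds for $Y'$.

\subsection{The parameter space}
Fix $n\geq 9$. A non-trivial automorphism of a smooth curve of genus three has at most $8$ fixed points, so $\mc M_{3,n}$ has trivial stabilizers. We put
$$d=n+4,\qquad \p=\p^{n+1}_\Z,\qquad W=H^0(\p,\Oo(1)),\qquad G=\mathrm{PGL}(W).$$
Let $\mathrm{Hilb}$ be the Hilbert scheme of subschemes of $\p$ of dimension one, degree $d$ and genus three. Let $H^\circ\subset \mathrm{Hilb}\times\p^{\times n}$ parametrize the smooth pointed curves embedded by the complete linear system of $\omega(D)$, where $D=p_1+\dots+p_n$. It is a $G$-torsor over $\mc M_{3,n}$. We denote by $H$ its reduced closure.

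Let $\Lambda_N$ be the $N$th Pl\"ucker bundle of $\mathrm{Hilb}$. For $N\gg0$ we linearize the action by the ample class $\frac{2}{N^2}\Lambda_N+a\sum_i\Oo_i(1)$, and we use the constants
$$a=2+\frac1{2n},\qquad c=\frac{2d+an}{n+2}=4+\frac{1}{2(n+2)}.$$
By Seshadri \cite{ses}, semistability is tested on geometric fibers by the numerical criterion, and $H^{ss}\to H^{ss}/\!\!/G$ is an affine morphism to a projective $\Z$-scheme.

\begin{defin}
Consider a geometric point of $H$ with cycle $\sum\mu_FF$, and a linear subspace $P$ cut out by $U\subset W$. We put $k(P)=\dim W/U$, we denote by $n(P)$ the number of markings in $P$, and we set $e(P)=\sum\mu_Fe_F$. Here $e_F=2\deg F$ if $F\subset P$. Otherwise $e_F$ is the degree of the base divisor of $U$ on the normalization of $F$.
\end{defin}

If $P$ is a point, $e(P)$ is the multiplicity of the cycle at $P$.

\begin{prop}\label{stab}
For $N\gg0$ every point of $H^\circ$ is stable, and every geometric point of $H^{ss}$ has the following properties.
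\begin{itemize}
\item[(S1)] For every $P$ we have $e(P)+2n(P)\leq 4k(P)$.
\item[(S2)] The markings are distinct points of multiplicity one.
\item[(S3)] If $U\neq0$ vanishes at all the markings, then $2d-e(P)>4\dim U$.
\end{itemize}
\end{prop}
\begin{proof}
Take a basis $x_0,\dots,x_{n+1}$ of $W$ with weights $r_0\geq\dots\geq r_{n+1}=0$. As $N\to\infty$, the Hilbert--Mumford index tends to
$$\mu=c\sum_j r_j-e-a\sum_i\min\{r_j\mid x_j(p_i)\neq0\},$$
where $e$ is the multiplicity, in the sense of \cite[\S2]{mum}, of the ideal $(t^{r_j}x_j)$ on the product of the curve with $\A^1$. The error is $O(N^{-1})\sum r_j$, uniformly on $H$. Indeed, $\Lambda_N$ is a quadratic polynomial in $N$ whose coefficients are three fixed linearized line bundles \cite{km}, and the index of each of these is $O(\sum r_j)$.

Give weight $0$ to $U$ and weight $1$ to a complement. Then $\mu=ck(P)-e(P)-an(P)$. These numbers lie in a discrete set, so for $N\gg0$ they are non-negative on $H^{ss}$. Now (S1) follows from $ck(P)<4k(P)+1$, and (S2) from $c-a<2$ and $c<1+2a$. Finally (S3) follows from $c(n+2)=2d+an$ and $c>4$.

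Consider a smooth curve. For a point $q$ and $i\geq1$ put $\rho_i(q)=\min\{r_j\mid\ord_qx_j<i\}$. The contribution of $q$ to $e$ is twice the area under a Newton polygon, and is at most $\sum_i(\rho_i(q)+\rho_{i+1}(q))$. If $B_k$ is the base divisor of $x_k,\dots,x_{n+1}$, we obtain
$$e+a\sum_i\rho_1(p_i)\leq(a+1)\sum_{q,i}\rho_i(q)=(a+1)\sum_k(r_{k-1}-r_k)\deg B_k.$$
By Riemann--Roch and Clifford's theorem, $\deg B_k\leq k$ for $k\leq n-2$, while $B_{n-1},B_n,B_{n+1}$ have degree at most $n,n+2,n+4$. Thus $\deg B_k\leq\frac{13}{10}k$ for all $k$. Since $\frac{13}{10}(a+1)<3.98$, we have $\mu\geq\frac1{50}\sum r_j$. This gives stability for $N\gg0$.
\end{proof}

We fix such an $N$.

\section{Semistable curves}\label{s3}

\subsection{A Cohen--Macaulay limit}
Let $x$ be a geometric point of $H^{ss}$. An \emph{arc} through $x$ is a map $\Spec R\to H$ sending the closed point to $x$ and the generic point into $H^\circ_\Q$, where $R$ is a complete discrete valuation ring with algebraically closed residue field $\Bbbk$. Arcs exist after extending the field of $x$, and we freely replace $R$ by finite extensions. Fix an arc, and let $\mc X\subset\p_R$ be the corresponding family.

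The next lemma starts from the reduced limit of \cite{ak} and applies elementary modifications in the style of Langton \cite{lan}.

\begin{lemma}\label{model}
There is a flat family $\mc C$ with a finite map to $\mc X$, which is an isomorphism on generic fibers, and whose special fiber $C$ has the following properties. It is a curve with $h^0(\Oo_C)=1$, and the $\Oo_\p$-module $\Oo_C$ has a filtration whose factors are quotients of $\Oo_\p$.
\end{lemma}
\begin{proof}
By semistable reduction we may assume that the normalization of $\mc X$ has reduced special fiber. It then has all the properties except perhaps the last one.

Given such a family $\mc C$, let $A\subset\Oo_C$ be the largest $\Oo_\p$-submodule having a filtration as in the statement. The class of sheaves with such a filtration is closed under quotients, extensions and tensor products. Therefore $A$ is a subalgebra, and $Q=\Oo_C/A$ has no non-zero section. In particular $Q$ has no non-zero subsheaf of finite length. If $Q\neq0$, define $\Oo_{\mc C'}=\ker(\Oo_{\mc C}\to Q)$. The exact sequence
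$$0\to Q\to\Oo_{C'}\to A\to0$$
shows that $C'$ is again a curve with $h^0(\Oo_{C'})=1$. The total length of $\Oo_{\mc C}/\Oo_{\mc X}$ at the generic points of the special fiber has dropped, so the process ends.
\end{proof}

We denote by $L$ the pullback of $\Oo(1)$ to $C$. The cycle of $C$ pushes forward to the cycle of $x$, so $e(P)$ can be computed on $C$. By (S2) the markings lift to distinct smooth points of $C$, and we put $M=L(-D)$. By (S3) the map $W\to H^0(L)$ is injective.

For a subcurve $Y$, let $d_Y$ be its degree and $n_Y$ its number of markings. If $0\neq U\subset W\cap H^0(M)$ is annihilated by $I_Y$, then every component not contained in $P$ appears in $Y$ with its full multiplicity. So (S3) gives
\begin{equation}\label{supp}
d_Y>2\dim U\qquad\text{and}\qquad d_Y\geq5,
\end{equation}
the second inequality being obtained from a line in $U$.

\begin{lemma}\label{special}
If $H^1(L)\neq0$, there is a subcurve $Z\subset C$ which $W$ embeds as a plane quartic. For any subcurve $Y$ we then have $h^1(L|_Y)=1$ if $Z\subset Y$, and $h^1(L|_Y)=0$ otherwise.
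\end{lemma}
\begin{proof}
Let $Z$ be the support of a non-zero map $L\to\omega_C$. Since $h^1(\Oo_Z)\leq h^1(\Oo_C)=3$, we have
$$h^0(L|_Z)\leq3,\qquad 0<d_Z\leq-2\chi(\Oo_Z)\leq4.$$
So $Z$ maps to a plane, and by Lemma \ref{model} the sheaf $\Oo_Z$ is filtered by structure sheaves of subschemes of this plane. A subscheme of degree $b\geq0$ has $\chi\geq b(3-b)/2$, with equality only for a divisor. The inequalities force a single factor, which is a quartic.

Now $H^0(\omega_C)=H^0(\omega_Z)$ generates $\omega_Z$, so $Z$ does not depend on the map. It follows that $\Hom(L,\omega_C)=H^0(\Oo_Z)=\Bbbk$, and the last assertion follows by duality.
\end{proof}

Put $\Phi(Y)=d_Y-n_Y+2\chi(\Oo_Y)$, so that $\Phi(C)=0$. Suppose $\emptyset\neq Y\neq C$, and let $P$ be the linear span of $Y$. As $C$ is connected we have $e(P)>2d_Y$, and (S1) becomes
\begin{equation}\label{basic}
0<e(P)-2d_Y\leq2\Phi(Y)+4\bigl(k(P)-\chi(L|_Y)\bigr).
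\end{equation}
Together with Lemma \ref{special}, this proves the following.

\begin{lemma}\label{phi}
Let $\emptyset\neq Y\neq C$. If $\Phi(Y)\leq0$, then $Z$ exists and is contained in $Y$, the map $W\to H^0(L|_Y)$ is surjective, and $\Phi(Y)\geq-1$.
\end{lemma}

\subsection{The two types}
On the generic fiber $\omega\cong\Oo(1)(-D)$. After rescaling, this isomorphism extends to a map $\psi\colon\omega_{\mc C/R}\to\Oo_{\mc C}(1)(-D)$ whose restriction $\psi_0\colon\omega_C\to M$ is non-zero.

\begin{prop}\label{types}
Exactly one of the following holds.
\begin{enumerate}
\item \emph{Gorenstein type:} $\psi_0$ is an isomorphism and $H^1(L)=0$.
\item \emph{Quartic type:} $H^1(L)\neq0$, no marking lies on $Z$, and $\psi_0$ induces an isomorphism $\omega_C/\omega_Z\cong I_ZM$.
\end{enumerate}
\end{prop}
\begin{proof}
Write $\ker\psi_0=\omega_Y$, with $Y\neq C$. Local sections of $\omega_{\mc C/R}$ satisfy $\psi(\alpha)\beta=\psi(\beta)\alpha$, since this holds generically. Hence $\psi_0$ embeds $\omega_C/\omega_Y$ in $I_YM$, and comparing Euler characteristics shows that the cokernel has length $-\Phi(Y)$. If $Y$ is empty we are in case (1), because $H^1(\omega_C(D))$ is dual to $H^0(\Oo_C(-D))=0$. Otherwise Lemma \ref{phi} applies to $Y$, and we continue in two steps.

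\emph{Step 1.} We prove that $h^1(M)=1$. Let $\phi_0$ be the composition $M\to L\to\omega_Z\subset\omega_C$, and let $\phi\colon M\to\omega_C$ be any non-zero map, with support $Y_1$. The colength of $M|_{Y_1}$ in $\omega_{Y_1}$ is $-\Phi(Y_1)$. By Lemma \ref{phi} it is at most one, and $Z\subset Y_1$.

Let $J\subset M|_{Y_1}$ be the preimage of $\omega_Z$. Then $\phi$ identifies $J$ with $\omega_Z$, or with $I_q\omega_Z$ for a point $q$. As $\omega_Z$ is globally generated, $\Hom(J,\omega_Z)=H^1(J)^\vee$ has dimension one. So $\phi_0-b\phi$ vanishes on $J$ for some $b\in\Bbbk$. If this map were non-zero, its support would contain $Z$ as well, and the cycle of $C$ would contain twice the cycle of $Z$. This contradicts (S1) for the plane of $Z$. Therefore $\phi$ is proportional to $\phi_0$.

\emph{Step 2.} By Step 1 the map $H^0(L)\to L|_D$ is surjective. Since $W\to H^0(L|_Y)$ is surjective, the markings on $Y$ are linearly independent in $\p$.

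Near a marking the divisor of $\psi$ is vertical, so its value $b_i\in R$ along $p_i$ is a unit exactly when $p_i\notin Y$. The residue theorem gives a linear relation among the sections $p_i$, with coefficients $b_i^{-1}$. If some marking were on $Y$, clearing denominators and reducing would give a relation among the markings on $Y$. Thus $n_Y=0$. Then $\Phi(Y)\leq0$ gives $d_Y\leq-2\chi(\Oo_Y)\leq4$. So $Y=Z$ and $\Phi(Y)=0$.
\end{proof}

\begin{rmk}\label{residues}
In both types $\psi$ is an isomorphism away from $Z$, so a section of $L$ has residues at the markings. In the quartic type $I_Z$ has no cohomology, hence neither has its dual $\omega_C/\omega_Z\cong I_ZM$, and $H^0(M)=H^0(\Oo_Z(1))$. Counting dimensions we find, in both types,
$$W=\Bigl\{w\in H^0(L)\ \Big|\ \sum_i\res_{p_i}w=0\Bigr\},\qquad V:=H^0(M)\subset W,\qquad\dim V=3.$$
In particular $\sum\res_{p_i}=0$ is the only linear relation among the markings.
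\end{rmk}

\subsection{Blocks}
\begin{defin}
Cut $C$ at all its separating nodes which do not lie on $Z$. The resulting connected curves are the \emph{blocks} of $C$. The \emph{special points} of a block $B$ are its markings and the points at which it was cut. They form a divisor $D_B$, and we put $M_B=L|_B(-D_B)$.
\end{defin}

Each block has $h^0(\Oo_B)=1$, and the genera of the blocks add up to three. The map $\psi_0$ induces a map $\omega_B\to M_B$ which is an isomorphism away from $Z$.

\begin{lemma}\label{nef}
Let $B$ be a block which is not integral. Then $\deg M_B|_F\geq0$ for every component $F$. If equality holds, then $F\cong\p^1$, $\mu_F=1$ and $F\not\subset Z$. If moreover $F$ meets $Z$, then it meets the rest of $B$ in a single reduced point.
\end{lemma}
\begin{proof}
If $\mu_F>1$ or $F\subset Z$, then $F$ has no special point and the degree is positive. Otherwise let $F'$ be the closure of $B\setminus F$, and consider the injections
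$$\omega_F\to\omega_B/\omega_{F'}\to M_B|_F.$$
The colength of the first one is the length of $F\cap F'$, and the second one is not surjective at any point of $Z$. As $B$ has no separating node away from $Z$, the total colength $\deg M_B|_F+2\chi(\Oo_F)$ is at least two. All the assertions follow.
\end{proof}

A block of genus zero has $\deg M_B=-2$. It is therefore a projective line, and it has at least three special points because $L$ is ample.

\begin{prop}\label{quartic}
In the quartic type, the block containing $Z$ is the union of $Z$ and of $m$ smooth rational curves $F_1,\dots,F_m$, where $F_j$ meets the rest of the block in one reduced point $q_j\in Z$. We have $m\leq4$, and the points $q_j$ are not collinear. The other blocks are rational, and $C\to\p$ is an embedding.
\end{prop}
\begin{proof}
This block $B$ has genus three, so the other blocks are rational. Since $\omega_B\to M_B$ has kernel and cokernel isomorphic to $\omega_Z$, we have $\deg M_B=4=\deg M_B|_Z$. Lemma \ref{nef} and the connectedness of $B$ give the description of $B$. For the plane of $Z$, condition (S1) gives $8+m\leq12$. An element of $V$ vanishing at all the $q_j$ would be supported on $Z$, against \eqref{supp}.

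Let $T_j$ be the union of $F_j$ and of the trees attached to it, so that $L|_{T_j}=\omega_{T_j}(D+2q_j)$. The bundle $L$ is very ample, since $C$ is obtained from $Z$ by attaching rational curves one at a time at reduced points. There is a section of $L$ supported on $T_j$ with non-zero sum of residues. Hence $W$ surjects onto the sections of $L$ on the closure of $C\setminus T_j$. As three of the $q_j$ are distinct, every subscheme of length two lies in one of these closures.
\end{proof}

Observe that either the $q_j$ are distinct, or $m=4$ and exactly two of them coincide.

\begin{prop}\label{gor}
In the Gorenstein type, $C\to\p$ is an embedding and $C$ is a local complete intersection. For every block $B$ and every subcurve $\emptyset\neq Y\neq B$ we have $\kappa_B(Y)\geq2$.
\end{prop}
\begin{proof}
For the first assertion we use the method of \cite{cfhr}. Suppose that $H^1(I_\xi L)\neq0$ for a subscheme $\xi$ of length two. A non-zero map $I_\xi L\to\omega_C$ induces an injection $I_\xi\Oo_Y\otimes L\to\omega_Y$ for some non-empty subcurve $Y$. Then $0<d_Y\leq2-2\chi(\Oo_Y)\leq2h^0(\omega_Y)$, which contradicts \eqref{supp} for $U=H^0(\omega_Y)$.

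By (S1) every point of $C$ has multiplicity at most four. A Gorenstein Artin ring of length at most four has embedding dimension at most two. So $C$ has embedding dimension at most three everywhere, and Gorenstein rings of codimension at most two are complete intersections.

Let $\widehat Y$ be the union of $Y$ with the parts of $C$ attached to $B$ at points of $Y$. Then $\kappa_B(Y)=\Phi(\widehat Y)\geq1$ by Lemma \ref{phi}. Suppose that equality holds. As $B$ has no separating node, $Y$ and its residual $Y'$ in $B$ have a common component. For the span $P$ of $\widehat Y$, this component contributes at least two to $e(P)-2d_{\widehat Y}$, a number which is at most two by \eqref{basic}. So no component outside $P$ meets $P$. Thus all the components lie in $P$, and $d-d_{\widehat Y}=1$. The same holds for $Y'$, which gives the contradiction $d=2$.
\end{proof}

In both types Nakayama's lemma gives $\mc C=\mc X$. Thus $C$ is the scheme parametrized by $x$, and it does not depend on the arc.

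\section{Singularities of the semistable locus}\label{s4}

\subsection{Points of Gorenstein type}
In this subsection $C$ is of Gorenstein type. If a connected Gorenstein curve $B$ of positive genus has $\kappa_B(Y)\geq2$ for all $\emptyset\neq Y\neq B$, then $\omega_B$ is globally generated \cite[Theorem 3.3]{cfhr}. This applies to the blocks of $C$. We call a component of $B$ \emph{vertical} if $\omega_B$ has degree zero on it.

\begin{lemma}\label{canonical}
Let $B$ be a block of genus two or three, and let $\pi\colon B\to\overline B$ be its canonical model. Then $R\pi_*\Oo_B=\Oo_{\overline B}$, and $\overline B$ is one of the following:
\begin{enumerate}
\item a double cover $y^2+hy=f$ of $\p^1$, with $\deg y=3$;
\item a plane quartic;
\item a double cover $y^2+hy=f$ of a reduced plane conic, with $\deg y=2$.
\end{enumerate}
Suppose that the union $\Gamma$ of the vertical components over a point $q$ is non-empty. Then $\Gamma$ is reduced and connected of genus zero, $\kappa_B(\Gamma)=2$, and $\overline B$ is singular at $q$. If $q$ lies on a multiple component, then all the components of $B$ meeting $\Gamma$ pass through one point of $\Gamma$.
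\end{lemma}
\begin{proof}
Choose a base point free canonical pencil $\varrho\colon B\to\p^1$. From $h^0(\Oo_B)=1$ we get $H^0(\omega_B^{-j})=0$ for $j>0$, and dually $H^1(\omega_B^{j+1})=0$. Hence $R^1\varrho_*\Oo_B=0$ and $\varrho_*\Oo_B$ is locally free. By duality $\varrho_*\Oo_B\cong(\varrho_*\Oo_B)^\vee(-3)$, as modules over $\varrho_*\Oo_B$. The canonical ring is therefore Gorenstein and free over $\Bbbk[x_0,x_1]$, with generators in degrees $0,3$ or $0,1,2,3$.

In genus two this gives (1). In genus three we can take generators $1,x_2,y,x_2y$, and the relations are $Q(x)=\varepsilon y$ and $y^2+hy=f$, for a quadratic form $Q$. This gives (2) if $\varepsilon\neq0$ and (3) otherwise. In the last case $Q$ is not the square of a linear form, since that form would vanish on all the components of $C$, against (S3).

The curve $\Gamma$ is reduced by Lemma \ref{nef}, and it is connected of genus zero because $R\pi_*\Oo_B=\Oo_{\overline B}$. So it meets its residual $Y$ in a scheme of length $\kappa_B(\Gamma)=2$. This scheme is contracted to the reduced point $q$, so the finite birational map $Y\to\overline B$ is not an isomorphism over $q$, and $q$ is singular. If $q$ lies on a multiple component, some point $o\in\Gamma\cap Y$ is not a node. By \S\ref{conv} it is then the only point of $\Gamma\cap Y$. A singular point of $\Gamma$ other than $o$ would cut off a subcurve with $\kappa_B=1$. So all the components of $\Gamma$ contain $o$.
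\end{proof}

\begin{prop}\label{unob}
We have $H^1(C,\mc T^1_C)=0$, where $\mc T^1_C=\mc Ext^1(\Omega_C,\Oo_C)$.
\end{prop}
\begin{proof}
The sheaf $\mc T^1_C$ has finite support away from the multiple components. By Lemma \ref{nef} these lie in blocks of genus at least two, so it is enough to treat such a block $B$. Let $\overline Y\subset\overline B$ be the union of the multiple components, with their scheme structure. For $q\in\overline Y$ let $r_q$ be the number of vertical components over $q$, and put $\mathfrak a=\prod\mathfrak m_q^{r_q}$.

\emph{Step 1.} We show that every local section of $\mathfrak a\mc T^1_{\overline B}$ agrees generically with a section of $\pi_*\mc T^1_B$. The construction is a form of Knudsen's stabilization \cite{knu}.

Take a small affine neighborhood $\Spec A_0$ of $q$, and a smooth point $o_j$ on each vertical component over $q$. Let $A_j$ be the ring of functions on the complement of $o_1,\dots,o_j$ in $\pi^{-1}(\Spec A_0)$. Its spectrum is obtained from this complement by contracting the remaining vertical components. As $R^1\pi_*\Oo=0$ and $\omega_B$ is trivial there, $A_j$ is Gorenstein by duality.

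Let $\mathfrak n\subset A_{j-1}$ be the ideal of the image of $o_j$, and let $z\in A_j$ have a simple pole at $o_j$. Multiplication by $z$ is a map $\zeta\colon\mathfrak n\to A_{j-1}$. Filtering by the order of the pole, we get an exact sequence
$$0\to\mathfrak n[z]\xrightarrow{\ z-\zeta\ }A_{j-1}[z]\to A_j\to0.$$
Consider a first order deformation of $A_{j-1}$ whose class is in $\mathfrak n\,T^1(A_{j-1})$. The point $\mathfrak n$ lifts to a section, because the obstruction is the image of this class in $T^1(A_{j-1},\Bbbk)$. The map $\zeta$ lifts too, because $\Ext^1(\mathfrak n,A_{j-1})=0$. The cokernel of the lifted map $z-\zeta$ is a flat deformation of $A_j$, which agrees with the given one away from $q$. The claim follows by induction on $j$, using one factor of $\mathfrak m_q$ at each step.

\emph{Step 2.} Varying $f$, or the equation of the quartic, gives a generically surjective map $\Oo_{\overline B}(b)\to\mc T^1_{\overline B}$, with $b=6$ in genus two and $b=4$ in genus three. By Step 1 we obtain a generically surjective map from $\mathfrak a\Oo_{\overline Y}(b)$ to the quotient of $\pi_*\mc T^1_B$ by its largest subsheaf of finite length. So it suffices to prove that $H^1(\mathfrak a\Oo_{\overline Y}(b))=0$.

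A multiple component $F$ is a smooth rational curve of degree $d_F\leq2$. Put $r_F=\sum_{q\in\pi(F)}r_q$. By Lemma \ref{canonical}, $F$ meets $r_F$ vertical components, and also every non-vertical component whose image meets $\pi(F)$. By (S1) for the span of $F$, the sum of the multiplicities of all these components is at most $4(d_F+1)-2\mu_Fd_F$. This excludes $\mu_F=4$ and gives the last column below. The middle column lists the degrees of the factors of a filtration of $\Oo_{\overline Y}(b)$ by line bundles on the components.
\begin{center}
\begin{tabular}{lcc}
$\overline Y$ & degrees & bound on $r_F$\\ \hline
double structure on $\p^1$, case (1) & $6,3$ & $4$\\
double structure on a smooth conic, case (2) or (3) & $8,4$ & $4$\\
one double line, case (2) & $4,3$ & $4$\\
one double line, case (3) & $4,2$ & $3$\\
one triple line, case (2) & $4,3,2$ & $2$\\
two double lines, case (2) or (3) & $4,3,2,1$ & $2$
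\end{tabular}
\end{center}
In the induced filtration of $\mathfrak a\Oo_{\overline Y}(b)$ each degree drops by at most $r_F$. All the factors therefore have degree at least $-1$, and $H^1$ vanishes.
\end{proof}

\begin{teo}\label{smoothA}
The scheme $H^{ss}$ is smooth over $\Z$ at the points of Gorenstein type.
\end{teo}
\begin{proof}
Consider the stack of pointed local complete intersection curves of genus three, with distinct smooth markings, such that $h^0(\Oo)=1$, $H^1(\mc T^1)=0$ and $\omega(D)$ is very ample. It is smooth over $\Z$, since the obstructions lie in $H^1(\mc T^1)$. The projective frames of $H^0(\omega(D))$ form a smooth scheme $\mc P$. It is locally closed in $\mathrm{Hilb}\times\p^{\times n}$, because triviality of a line bundle is a locally closed condition on a family with $h^0(\Oo)=1$. The locus of Gorenstein type is open in the reduced scheme $H$, and its points lie in $\mc P$. It is thus open in the closure of $H^\circ$ in $\mc P$, which is a connected component of $\mc P$.
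\end{proof}

\subsection{Points of quartic type}
We denote by $\widetilde H$ the normalization of $H^{ss}$, and by $\Delta\subset\A^6_\Z$ the scheme of $2\times3$ matrices of rank at most one. The scheme $\Delta$ is normal, and the blow-up of its zero section is smooth over $\Z$.

\begin{teo}\label{smoothB}
Near a point of quartic type, $\widetilde H$ is either smooth over $\Z$ or, \'etale locally, smooth over $\Delta$.
\end{teo}
\begin{proof}
It is enough to treat a closed point $x$. We extend scalars to the strict henselization of $\Z$ at its residue characteristic. We will construct a birational map to an explicit scheme, and show that it is an isomorphism near $x$.

By Remark \ref{residues}, near $x$ the markings vary in a single $G$-orbit of configurations. So we may replace $\widetilde H$ by the normal subscheme $S$ on which the markings are fixed. Then the functionals $\res_{p_i}$ on $W$ are fixed, and so is a decomposition $W=V\oplus W'$. A general point of $S$ is a smooth pointed curve with an isomorphism $W\cong H^0(\omega(D))$ respecting residues. Let $I_j$ be the set of markings on the tail $T_j$ of $x$. We number the markings so that $p_j\in I_j$ for $j\leq m$, and so that $q_1=q_2$ if two attaching points coincide.

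\emph{Step 1: the explicit scheme.} Choose a basis $\eta_0,\eta_1,\eta_2$ of $V$ such that $\eta_0$ vanishes at no $q_j$ and on no component of $Z$, and put $\xi_i=\eta_i/\eta_0$. Normalize the equations $f(\xi_1,\xi_2)$ of the quartics near $Z$ by a general affine linear condition. For a point $q$ with $f(q)=0$ put $u=\xi-q$ and write $f=u_1f_1+u_2f_2$, using divided differences. For a scalar $t$, define $K(f,t,q)\subset\A^2_\xi\times\p^1_z$ by
\begin{equation}\label{matrix}
\operatorname{rank}\begin{pmatrix}u_1&u_2&t\\-f_2&f_1&z\end{pmatrix}\leq1,
\end{equation}
homogenizing the two minors which contain $z$. If $f$ is smooth and $t\neq0$, this is the graph of $t\zeta_q$, where $\zeta_q=f_1/u_2=-f_2/u_1$. If $t=0$, it is the union of the affine quartic and of the line $u=0$. The family $K$ is smooth at the points with $t=0$ and $z\neq0$.

Let $\Sigma$ parametrize the following data:
\begin{itemize}
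\item an equation $f$, a scalar $t$, and points $q_1,\dots,q_m$ of $f=0$;
\item for each $j$, a point of the Fulton--MacPherson space \cite{fm} of configurations indexed by $I_j$ on the smooth locus of $K(f,t,q_j)$, with $p_j$ over $z=\infty$;
\item an element of $\Hom(W',V)$;
\item only if $q_1=q_2$ at $x$, a point $(q_2,\alpha)$ of $K(f,t,q_1)$ over $q_2$.
\end{itemize}
We consider $\Sigma$ near $t=\alpha=0$ and near the values of $f$ and $q_j$ given by $x$. If these $q_j$ are distinct, they impose independent conditions on quartics, and $\Sigma$ is smooth. If $q_1=q_2$, a double point at $q_1$ and the points $q_3,q_4$ impose independent conditions. The six entries of \eqref{matrix} at $(q_2,\alpha)$ then define a smooth map $\Sigma\to\Delta$.

Fix a conic which contains no $q_j$ and no component of $Z$, and let $\Xi$ be its intersection with $f=0$. For $f$ near $Z$, choose a retraction of the inclusion of vector bundles $V\to H^0(\Oo_\Xi(1))$.

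We define $\Theta\colon S\dashrightarrow\Sigma$. The canonical image of a general curve gives $f$, the relation $t\eta_0=d\xi_1/(\partial f/\partial\xi_2)$ gives $t$, and the markings give the $q_j$, the configurations and $\alpha$. Restriction to $\Xi$, followed by the retraction, gives the map $W'\to V$. These data determine the pointed curve and the isomorphism $W\cong H^0(\omega(D))$, so $\Theta$ is birational.

\emph{Step 2: limits along arcs.} Consider an arc of $S$ through $x$ whose generic point maps to the generic point of $S$. Let $\mc C\to\mc B$ contract the trees attached to the $F_j$. We glue $\Oo(1)$ near $Z$ to $\omega_{\mc B/R}$ away from $Z$ by means of $\psi$. The resulting line bundle restricts to $M_B$ and is generated by $V$. It gives a map $\pi\colon\mc B\to\p^2_R$ which embeds $Z$ and contracts the $F_j$. On the special fiber $R\pi_*\Oo=\Oo_Z$. Hence $R\pi_*\Oo_{\mc B}=\Oo_{\mc Z}$, for a flat family $\mc Z$ of quartics with special fiber $Z$.

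Let $p\in I_j$ and $q=\pi(p)$. Over the affine plane there is a function on $\mc B$ whose polar divisor is exactly the section $p$. It multiplies $I_q$ into $\Oo_{\mc Z}$. As $\mc Hom(I_q,\Oo_{\mc Z})$ is generated by $1$ and $\zeta_q$, we may take this function to be $\tau\zeta_q$ with $\tau\in R$. The form $\eta_0$ generates $\omega_{\mc B/R}$ along $p$, so $\res_p(\tau\zeta_q\eta_0)=-\tau/t$ is a unit. Thus $t\in R$, and $z_p=t\zeta_q$ has polar divisor $p$. The element $t$ is not a unit, because $\zeta_q$ is not regular on $Z$. It follows that
\begin{equation}\label{zp}
\text{$z_p$ vanishes on $Z$ and on $F_i$ for $i\neq j$, and maps $F_j$ isomorphically to $\p^1$.}
\end{equation}
On $F_j$ the form $\eta_0$ has only a double pole, at $q_j$, so the residue computation gives $\eta_0=-d(1/z_p)$.

By \eqref{zp}, the map $(\pi,z_{p_j})$ identifies a neighborhood of $F_j\setminus\{q_j\}$ in $\mc B$ with an open subset of $K(f,t,q_j)$. So $\Theta$ has a limit along the arc. This limit consists of $Z$, the points $q_j$, the values $t=\alpha=0$, the pointed trees $T_j$ with the coordinates $z_{p_j}$, and the map $W'\to V$ obtained from $\Xi\subset Z$.

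The limit depends only on $x$. Indeed, the isomorphism $L|_{T_j}\cong\omega_{T_j}(D+2q_j)$ is normalized by the residues, and $z_{p_j}$ is determined by its pole and by $\eta_0=-d(1/z_{p_j})$. Conversely the limit determines $(C,D)$, the gluing of $\Oo_Z(1)$ to the bundles $\omega_{T_j}(D+2q_j)$, and the inclusion of $V\oplus W'$ in $H^0(L)$. So it determines the image of $x$ in $H$.

A normal noetherian local domain is the intersection of the discrete valuation rings of its fraction field which dominate it. Hence $\Theta$ is regular at $x$.

\emph{Step 3: quasi-finiteness.} Near $x$, the cohomology of $\Oo(1)$ on the fibers is computed by a complex $(0,t')\colon (W\otimes\Oo_S)\oplus\Oo_S\to\Oo_S$, and $t'=0$ is the locus of quartic type. On an arc through $x$, the section $z_{p_1}\eta_0$ vanishes modulo $t$ away from the fiber of $\pi$ over $q_1$. It therefore extends by zero to a global section of $\Oo(1)$ modulo $t$. Its residues add up to $-1$, so its restriction to $C$ is not in $W$. Thus $t$ divides $t'$ on every such arc, and hence in the local ring of $S$ at $x$.

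Let $x'$ be a point near $x$ with $\Theta(x')=\Theta(x)$. Then $t(x')=0$, so $x'$ is of quartic type, with the same quartic and the same images of the markings in the plane. By \eqref{zp} applied to $x'$, two markings $p,p'$ are on the same tail exactly when $z_p(p')\neq0$. The values of $\Theta$ show that each $I_j$ lies on one tail. They also show that these tails are distinct, where we use $\alpha=0$ if $q_1=q_2$. By Step 2, $x'$ and $x$ have the same image in $H$.

So $\Theta$ is birational and quasi-finite at $x$, with normal target. By Zariski's main theorem it is an isomorphism near $x$.
\end{proof}

\section{Stabilizers}\label{s5}

\subsection{Differentials and special points}
\begin{lemma}\label{count}
Let $C$ be of Gorenstein type, let $B$ be a block of genus $g\geq1$, and let $0\neq\eta\in H^0(\omega_B)$ have support $Y$.
\begin{enumerate}
\item The block $B$ has at least five special points.
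\item If $g=3$, $\deg\omega_B|_Y=4$ and $\kappa_B(Y)=2$, then $Y$ has at least three special points.
\item The form $\eta$ is non-zero at some special point. It is non-zero at three of them if $\deg\omega_B|_Y\leq2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $s_Y$ be the number of special points on $Y$. Differentials on $B$ vanish at the special points when they are regarded as sections of $L$. For $U=H^0(\omega_B)$, condition (S3) gives $4g<s_B+2\deg\omega_B$, which is (1).

In (2) the residual $Y'$ is vertical, and $U=H^0(\omega_Y)$ has dimension at least two. No component of $Y$ lies in $P$, and $P$ contains the scheme $Y\cap Y'$ of length two. The multiplicity of an ideal on a curve is at least its colength, so (S3) gives $8<2d_Y-s_Y-2=s_Y+6$.

The cokernel of $\eta\colon\Oo_Y\to\omega_Y$ has even length $z=-2\chi(\Oo_Y)=\deg\omega_B|_Y-\kappa_B(Y)$, and $\eta$ is non-zero at $s_Y-z$ or more special points. If $Y=B$, assertion (3) follows from (1). Otherwise $z$ is $0$ or $2$ by Proposition \ref{gor}. If $z=2$ we are in the situation of (2). If $z=0$, then \eqref{supp} gives $s_Y\geq5-\deg\omega_B|_Y$.
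\end{proof}

\begin{lemma}\label{pair}
In case (3) of Lemma \ref{canonical} there are two special points with the following properties. Their images on the conic are distinct and span a line which is not a component of the conic. The images of the other special points are not collinear.
\end{lemma}
\begin{proof}
By Lemma \ref{count}(3) the images of all the special points are not collinear.

Suppose that the conic is a pair of lines. Lemma \ref{count}(3), applied to their equations, gives three special points over each line, away from the vertex. We remove one point from each of these two sets. If some special point lies over the vertex, any choice works. Otherwise one of the lines carries two distinct images, and we choose so that this remains true.

Suppose that the conic is smooth. We claim that at least three special points lie outside any given fiber. If the fiber is finite it contains at most two of them, and the claim follows from Lemma \ref{count}(1). Otherwise it is a connected vertical curve, by Lemma \ref{canonical}, and we apply Lemma \ref{count}(2) to a general line through its image. Now there are at least five special points, in at least three fibers. If exactly three fibers are occupied, the claim shows that two of them contain more than one point. So we can always remove two points from different fibers and leave three fibers occupied.
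\end{proof}

\subsection{The action on the special points}
\begin{teo}\label{diag}
The stabilizer group scheme of any geometric point of $H^{ss}$ is contained in a torus of $G$.
\end{teo}
\begin{proof}
By Remark \ref{residues} the stabilizer lifts to a subgroup $A\subset\mathrm{GL}(W)$ which fixes the residues. Every block has at least three special points, so different nodes at which $C$ was cut induce different partitions of the markings. The group scheme $A$ preserves $Z$ and the singular subscheme of $C$, which is reduced at a node. So it fixes all the special points and preserves the blocks. Its action on the lines $M_B|_o$, for all the special points $o$, defines a homomorphism from $A$ to a torus.

We show that this homomorphism has trivial kernel. Then $A$ is a diagonalizable subgroup of $\mathrm{GL}(W)$, and the theorem follows. Let $\sigma$ be a point of the kernel with values in any $\Bbbk$-algebra; we omit the extension of scalars from the notation.

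In the quartic type, $V$ injects into the sum of the lines $M_B|_o$, because the $q_j$ are not collinear. So $\sigma$ acts trivially on $V$, hence on $Z$ and on $L|_Z$. For $w\in W$ the section $\sigma w-w$ lies in $V$ and vanishes on $Z$. It is thus zero.

In the Gorenstein type, it suffices to show that $\sigma$ acts trivially on $H^0(\omega_B(D_B))$ for every block $B$. This space is spanned by differentials $w$ with poles at no more than two special points. For such a $w$,
\begin{equation}\label{diff}
\text{$\sigma w-w\in H^0(\omega_B)$ vanishes at the special points where $w$ is regular.}
\end{equation}
If $B$ has genus at most two, Lemma \ref{count}(3) gives $\sigma w=w$.

Let $B$ have genus three. By \eqref{diff} and the same lemma, $\sigma$ is trivial on $V=H^0(\omega_B)$. It is enough to show that $\sigma$ is trivial on the canonical ring. Indeed, $\sigma w-w\in V$ then vanishes on a dense open subset of $\overline B$, and so is zero. If $\overline B$ is a plane quartic there is nothing more to prove.

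Otherwise take the two points $o,o'$ of Lemma \ref{pair}. Let $\ell\in V$ be the equation of the line through their images, and let $w$ have residues $1$ and $-1$ at $o$ and $o'$, and no other pole. By \eqref{diff} we have $\sigma w=w$. We claim that $\ell w\in H^0(\omega_B^2)$ is not in the image of $\mathrm{Sym}^2V$. This implies $\sigma y=y$ and ends the proof.

Suppose that $\ell w=s$ is a quadratic form. Locally on the conic, near the image of $o$, the section $(y-y(o))w$ is regular. So $(y-y(o))s$ is divisible by $\ell$ on $\overline B$. Taking the coefficient of $y$, we see that $s$ is divisible by $\ell$ on the conic. The same holds near the image of $o'$, so $s=\ell\eta$ with $\eta\in V$. Then $w-\eta$ is supported on vertical curves, and has at most one pole on each connected component of their union. Its residues vanish by the residue theorem, a contradiction.
\end{proof}

\section{The smooth model}\label{s6}

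\subsection{Removing the stabilizers}
We use the following result.

\begin{teo}[{see \cite[Theorem 1.2]{ber}}]\label{bergh}
Let $\mc Y$ be an algebraic stack, smooth and of finite presentation over a quasi-compact scheme, with finite inertia and diagonalizable stabilizers. There is a sequence of blow-ups and root constructions $\mc Y'\to\mc Y$, with smooth centers, such that the coarse space of $\mc Y'$ is smooth over the base. The sequence is functorial for smooth stabilizer preserving maps.
\end{teo}

\begin{teo}\label{main}
For $n\geq9$ the space $\mc M_{3,n}$ is a dense open subscheme of a smooth projective $\Z$-scheme $X_n$ with geometrically connected fibers.
\end{teo}
\begin{proof}
Call an integral $G$-scheme $H'$ of finite type over $\Z$ \emph{admissible} if the following hold. Its stabilizers are contained in tori. It has an affine invariant map $\varpi\colon H'\to Y$ to a projective $\Z$-scheme, with $\Oo_Y=(\varpi_*\Oo)^G$. Over a dense open subset of $Y$ this map is $H^\circ\to\mc M_{3,n}$. By Proposition \ref{stab} and Theorem \ref{diag}, $\widetilde H$ is admissible.

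Blow up an invariant closed subscheme of an admissible $H'$, disjoint from $H^\circ$, and let $E$ be the exceptional divisor. The invariant direct images of the sheaves $\Oo(-jE)$, for $j\geq0$, form a finitely generated $\Oo_Y$-algebra \cite{ses}. Its $\Proj$ is projective over $Y$. The \emph{semistable part} of the blow-up, where some local invariant section of positive degree does not vanish, is therefore admissible again.

\emph{Step 1.} We blow up the reduced locus where $\widetilde H$ is not smooth over $\Z$, and take the semistable part. By Theorems \ref{smoothA} and \ref{smoothB} we get an admissible scheme $H'$ which is smooth over $\Z$.

\emph{Step 2.} We make the stabilizers finite by Kirwan's procedure \cite{kir}. Let $r>0$ be their maximal dimension, and let $F\subset H'$ be the reduced closed locus where it is attained. We check with a Luna slice that $F$ is smooth over $\Z$.

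Take a closed point $x\in F$, and pass to the strict henselization of the base. After translating $x$, its stabilizer is the special fiber of a diagonalizable subgroup $A$ of the split maximal torus. On an invariant affine neighborhood, choose $A$-eigenfunctions vanishing at $x$ whose differentials form a basis of the cotangent space of the orbit. Near $x$ they cut out a smooth $A$-invariant subscheme $S$, and $G\times^AS\to H'$ is \'etale. This map preserves the dimension of the stabilizers. So $F$ pulls back to $G\times^AS^T$, where $T$ is the maximal subtorus of $A$. The fixed scheme $S^T$ is smooth over the base, and $T$ has no zero weight on its normal bundle.

The blow-up of $F$ is thus smooth over $\Z$. If a point of it has a stabilizer of dimension $r$, then it lies on $E$ and the corresponding torus acts non-trivially on the fiber of $\Oo(-E)$. Such a point is not semistable. Passing to the semistable part therefore lowers $r$, and after finitely many steps all the stabilizers are finite.

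\emph{Step 3.} The stack $\mc Y=[H'/G]$ is now smooth over $\Z$, with finite diagonalizable stabilizers, and the projective scheme $Y$ is its adequate moduli space. A stack with quasi-finite separated diagonal which has an adequate moduli space has finite inertia, and that space is its coarse space \cite[Theorems 7.2.1 and 8.3.2]{alp}. We apply Theorem \ref{bergh}, and let $X_n$ be the coarse space of $\mc Y'$.

A root construction does not change the coarse space. A blow-up induces a projective map of coarse spaces, because a power of its relatively ample bundle descends. So $X_n$ is a smooth projective $\Z$-scheme. By functoriality for the two maps $\mc Y\leftarrow\mc M_{3,n}\to\Spec\Z$, the sequence is trivial over $\mc M_{3,n}$. Finally, the generic fiber of $X_n$ is geometrically connected, and therefore so are all the fibers.
\end{proof}

\subsection{Galois representations}
All cohomology groups are taken over $\overline\Q$ with coefficients in $\overline\Q_\ell$, and $\overline\Q_\ell(-1)$ has Hodge--Tate weight $1$.

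\begin{teo}\label{galois}
Let $\rho$ be an irreducible constituent of $H^i_!(\mc A_3,\mathbb V_\lambda)$ or $H^i_!(\mc M_3,\mathbb V_\lambda)$ which has $0$ or $w=i+|\lambda|$ as a Hodge--Tate weight. Then $\rho$ is a constituent of $H^w(X_n)$ for every $n\geq\max(9,3|\lambda|+1)$.
\end{teo}
\begin{proof}
Let $Y$ be the coarse space over $\Q$ of the $|\lambda|$th fiber power of the universal abelian variety over $\mc A_3$, or of the universal Jacobian over $\mc M_3$. The local system $\mathbb V_\lambda$ is a summand of the relative cohomology in degree $|\lambda|$, and multiplication by integers splits the Leray spectral sequences. So $\rho$ is a constituent of $H^w_!(Y)$.

Let $\overline Y$ be a smooth projective compactification of a resolution of $Y$. Since $Y$ satisfies Poincar\'e duality, the map $H^w_c(Y)\to H^w(Y)$ factors through $H^w(\overline Y)$. Hence $\rho$ is a constituent of $H^w(\overline Y)$.

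The Torelli map is dominant in genus three. The divisor classes $p_{3j-2}+p_{3j-1}+p_{3j}-3p_n$, for $1\leq j\leq|\lambda|$, therefore define a dominant map $\mc M_{3,n,\Q}\to Y$. So $H^w(\overline Y)$ injects into $H^w(X')$, for a smooth projective variety $X'$ birational to $X_{n,\Q}$.

By weak factorization \cite{akmw}, $X'$ and $X_{n,\Q}$ are joined by blow-ups and blow-downs of smooth projective varieties along smooth centers. A blow-up changes $H^w$ by summands $H^{w-2j}(F)(-j)$ with $j\geq1$. Their Hodge--Tate weights lie between $1$ and $w-1$, so none of them contains $\rho$.
\end{proof}

\begin{rmk}\label{siegel}
Consider a Siegel cusp eigenform of degree three, level one and weight $k_1\geq k_2\geq k_3\geq4$, and put $\lambda=(k_1-4,k_2-4,k_3-4)$. By \cite[Chapter VI]{fc} it defines a non-zero class of Hodge type $(w,0)$ in $H^6_!(\mc A_3,\mathbb V_\lambda)$, where $w=k_1+k_2+k_3-6$. By the Hodge--Tate comparison, its Hecke eigenspace has an irreducible constituent with Hodge--Tate weight $w$, and this constituent occurs in $H^w(X_n)$. When the eigenspace is irreducible we thus realize all of it. We make no claim about constituents whose Hodge--Tate weights all lie strictly between $0$ and $w$.
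\end{rmk}

\end{document}
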